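\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Mott Gap in Non Solvable Fermionic Chains\\ at Arbitrarily Weak Coupling.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the half filled repulsive Hubbard model on any bipartite chain or ladder has a charge gap for every $U>0$, and that the attractive model has a spin gap for every $U<0$ and every filling. The hopping is an arbitrary bounded real matrix of finite range. Neither solvability nor periodicity is required, and the gap is uniform in the volume and in the hopping. The proof is non perturbative. A twist by $2\pi$ can be unwound inside $SU(2)$, and this gives a lower bound on its expectation which is the same at all length scales. Such a bound is incompatible with metallic behavior, and a contour expansion then produces the gap.
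\end{abstract}

\section{Introduction}

\subsection{Spinning fermionic chains}

A one dimensional metal can become an insulator in two ways: its band can be emptied or filled, or the interaction can open a gap in a band which is only partly occupied. The first transition was analyzed by Bonetto and Mastropietro \cite{BM} for non solvable spinless chains. They proved that, for weak interaction, Luttinger liquid behavior holds up to the edge of the band, beyond which one finds an insulator similar to the free one. The second transition, the Mott transition, has no counterpart in the free system. In spinning chains at half filling it is expected to occur for arbitrarily weak repulsion, whatever the details of the band \cite{Gi}. In this paper we prove that it does.

We consider fermions $a^\pm_{x,\sigma}$, with $x=1,\dots,L$ and $\sigma=\up,\dn$, and the Hamiltonian
\begin{equation}\label{hub}
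H=\sum_{x,y,\sigma}t_{xy}a^+_{x,\sigma}a^-_{y,\sigma}
+U\sum_x\Big(n_{x,\up}-\frac12\Big)\Big(n_{x,\dn}-\frac12\Big)
+\sum_{x<y}v_{xy}(n_x-1)(n_y-1),
\end{equation}
where $n_{x,\sigma}=a^+_{x,\sigma}a^-_{x,\sigma}$ and $n_x=n_{x,\up}+n_{x,\dn}$. We write $N_\sigma=\sum_xn_{x,\sigma}$ and $N=N_\up+N_\dn$. The couplings are real and satisfy
\begin{equation}\label{range}
t_{xy}=t_{yx},\qquad |t_{xy}|\le1,\qquad t_{xy}=v_{xy}=0\quad\hbox{if }|x-y|>R .
\end{equation}
The bound on $t_{xy}$ only fixes the unit of energy. The diagonal entries $t_{xx}$ contain the chemical potential and any external potential. The hopping is called {\it bipartite} if there are signs $\epsilon_x$ such that $t_{xy}=0$ whenever $\epsilon_x=\epsilon_y$. Ladders and tubes of any fixed width have the form \eqref{hub} once their sites are listed rung by rung. So do rings, if the sites are listed as $1,L,2,L-1,\dots$

Let $E_0$ be the lowest eigenvalue of $H$ on the whole Fock space, and let $K=H-E_0$. The 2-point Schwinger function in a normalized ground state $\Omega$ is
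\[
S_\sigma(x,y;x_0)=
\begin{cases}
\ \ \,\langle\Omega,a^-_{x,\sigma}e^{-x_0K}a^+_{y,\sigma}\Omega\rangle& x_0>0,\\
-\langle\Omega,a^+_{y,\sigma}e^{x_0K}a^-_{x,\sigma}\Omega\rangle& x_0\le0 .
\end{cases}
\]

\subsection{The non interacting case}

Take $U=v=0$ and nearest neighbor hopping $-1/2$. The dispersion relation is $-\cos k$, the Fermi points are $\pm\pi/2$, and the system is a metal: adding a particle costs $O(1/L)$, and the equal time Schwinger function decays like $|x-y|^{-1}$. The same happens for every periodic hopping with a band crossing zero energy.

A useful probe of this behavior is the {\it twist operator} of Lieb, Schultz and Mattis \cite{LSM},
\begin{equation}\label{twist0}
\exp\Big[2\pi i\sum_xf(x/\ell)(n_x-1)\Big],
\end{equation}
where $f$ grows smoothly from $0$ to $1$ on $[0,1]$. It creates a current in a window of length $\ell$. In the free metal its expectation tends to zero as $\ell\to\infty$, while in an insulator the modulus of the expectation should tend to one. This is a local form of the criterion of Resta and Sorella \cite{RS}, which develops the ideas of Kohn \cite{Ko}.

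\subsection{The interacting case}

Non solvable spinning chains have been constructed by Renormalization Group methods in \cite{BFM}, under two conditions: the band is not half filled, and the interaction is repulsive. If either condition fails, a marginal coupling grows along the flow and the expansion stops converging at a scale exponentially small in $1/|U|$. At that scale a gap is believed to be generated, in the charge sector at half filling and in the spin sector for attraction \cite{LE,Gi}. The mechanism is that of the Gross--Neveu model, for which mass generation was proved in \cite{KMR} when the number of components is large.

For the uniform nearest neighbor chain with $v=0$, Lieb and Wu computed the charge gap by Bethe ansatz \cite{LW}; the mathematical status of the solution is discussed in \cite{LW2,Go}. That method is lost as soon as one changes the hopping. For general hopping, spin reflection positivity \cite{Li} gives an upper bound on the compressibility \cite{KK} and shows that the charge gap is not smaller than the spin gap \cite{Ti}. Neither result excludes a metal. Finite size criteria of the kind used in the recent proof of the Haldane gap \cite{OA,Gr} start from a finite computation at given couplings and produce a gap for all excitations above the ground states. Here the correlation length diverges as $U\to0$, and a translation invariant half filled ring has neutral excitations of energy $O(1/L)$ \cite{YOA}. To our knowledge, no proof of the gap in a non solvable Hubbard chain at weak coupling was available.

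Our main result is the following.

\begin{theorem}\label{main}
Given $U\ne0$ and $R\ge1$, there exist $v_0,\Delta,\kappa,C>0$, depending only on $U$ and $R$, such that for all $L$ and all couplings satisfying \eqref{range} and $|v_{xy}|\le v_0$ we have:
\begin{enumerate}
\item For $U>0$ and bipartite hopping (Mott phase),
\begin{equation}\label{mott}
H\ge E_0+\Delta\,|N-L| .
\end{equation}
\item For $U<0$ and arbitrary hopping (Luther--Emery gap),
\begin{equation}\label{le}
H\ge E_0+\Delta\,|N_\up-N_\dn| .
\end{equation}
\item In both cases, and in every ground state,
\begin{equation}\label{decay}
|S_\sigma(x,y;x_0)|\le Ce^{-\kappa(|x-y|+|x_0|)} .
\end{equation}
In case 1 with $v=0$, the density correlation $\langle\Omega,(n_x-1)e^{-|x_0|K}(n_y-1)\Omega\rangle$ obeys the same bound.
\end{enumerate}
\end{theorem}

By \eqref{mott}, the ground states of $H-\mu N$ are exactly half filled for $|\mu|<\Delta$. Whenever the free system is a metal, the metal--insulator transition therefore takes place at $U=0$. The bound \eqref{le} is uniform in the chemical potential, including at the band edges where the Fermi velocity vanishes. It also holds for every realization of a bounded random or quasi periodic potential. A more general class of interactions is covered by Theorem \ref{gen} below.

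One step of the proof uses compactness. As a result we get no explicit value for $\Delta$, which should behave like $e^{-c/|U|}$ in the uniform chain, nor for $v_0$ in case 1. We make no claim on the sector which remains gapless.

The proof has three parts. For $v=0$ the charge is a generator of an $SU(2)$ symmetry \cite{YZ}, and the interaction can be represented by a white noise field coupled to the three generators, with a non negative weight. Since $SU(2)$ is simply connected, the twist \eqref{twist0} can be undone by shifting the noise, and in $1+1$ dimensions the $L^2$ norm of the shift does not depend on $\ell$. In section 2 we deduce that the expectation of the twist is bounded below uniformly in $\ell$. In section 3 we show that this forces a stiffness coefficient to vanish. It follows that the charge lying to the right of a point can be measured by a coarse grained variable which is almost an integer and almost conserved. In section 4 these variables are used in a Peierls argument in space-time, which is insensitive to gapless neutral modes.

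The idea that a non abelian symmetry destroys the stiffness in two dimensions is due to Polyakov \cite{Po}. His prediction for classical $O(N)$ models has recently been proved, see \cite{DHY} and the works discussed in \cite{Pe}. We do not use those results.

\section{The twist operator: estimates in finite volume}

\subsection{A class of Hamiltonians}

With $\sigma^1,\sigma^2,\sigma^3$ the Pauli matrices, set
\[
s^a_x=\sum_{\sigma,\sigma'}a^+_{x,\sigma}\sigma^a_{\sigma\sigma'}a^-_{x,\sigma'},\qquad
q_x=s^3_x=n_{x,\up}-n_{x,\dn},\qquad Q=\sum_xq_x .
\]
Then $(s^a_x)^2=q_x^2$ for each $a$. We write $s^a(\theta)=\sum_x\theta(x)s^a_x$, $q(\theta)=s^3(\theta)$ and $\vec s(\vec b)=\sum_x\vec b_x\cdot\vec s_x$.

A one body operator $\sum m_{x\sigma,y\sigma'}a^+_{x,\sigma}a^-_{y,\sigma'}$, not necessarily self-adjoint, is called {\it quaternionic} if $\sigma^2\overline m\sigma^2=m$. Real spin independent hoppings and the operators $is^a_x$ are quaternionic. Given an interval $I$, let $\mathcal C_\lambda(I)$ be the set of self-adjoint operators of the form
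\begin{equation}\label{cone}
A-\sum_\alpha B_\alpha^2,\qquad\quad \|A\|+\sum_\alpha\|B_\alpha\|^2\le\lambda,
\end{equation}
with $A$ and $B_\alpha$ quaternionic and supported in $I$. This set is compact, since it is the self-adjoint part of the convex hull of a compact set in finite dimension. On a finite interval $\Lambda$ we consider
\begin{equation}\label{class}
H_\Lambda=\frac u2\sum_{x\in\Lambda}|\vec s_x|^2+\sum_{[x,x+R]\subset\Lambda}(\Phi_x+\Psi_x).
\end{equation}
Here $\Phi_x\in\mathcal C_1([x,x+R])$ is invariant under global spin rotations, $\Psi_x\in\mathcal C_\lambda([x,x+R])$ commutes with $Q$, and $0\le\lambda\le1$. We write $K_\Lambda$, or simply $K$, for $H_\Lambda$ minus its lowest eigenvalue.

\begin{theorem}\label{gen}
Given $u>0$ and $R\ge1$, there exist $\lambda_0,\Delta>0$ such that every Hamiltonian \eqref{class} with $\lambda\le\lambda_0$ satisfies $K\ge\Delta|Q|$.
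\end{theorem}

We may always enlarge $\Lambda$ by sites which carry only the on-site term. The subspace where these sites are empty is invariant and contains a ground state. For this reason the boundary plays no role, and our finite volume estimates can be read with the convention $\vec s_x=0$ for $x\notin\Lambda$.

\medskip
\noindent{\it Proof of \eqref{mott} and \eqref{le} from Theorem \ref{gen}.}
We drop additive constants and take $v_0\le|U|/4R$. For $U<0$ the on-site interaction is $\frac{|U|}2q_x^2$. Since $n_x^2=2n_x-q_x^2$, up to real one body terms we have
\[
v_{xy}(n_x-1)(n_y-1)=-\tfrac12|v_{xy}|(n_x\mp n_y)^2-\tfrac12|v_{xy}|(q_x^2+q_y^2),
\]
where $\pm$ is the sign of $v_{xy}$. For $U>0$ we apply the transformation $a^\pm_{x,\dn}\to\epsilon_xa^\mp_{x,\dn}$. It preserves the hopping, maps $n_x-1$ to $q_x$, and turns the on-site interaction into $\frac U2q_x^2$. Moreover
\[
v_{xy}q_xq_y=-\tfrac12|v_{xy}|\big(iq_x\pm iq_y\big)^2-\tfrac12|v_{xy}|(q_x^2+q_y^2).
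\]
In both cases the total coefficient of $q_x^2=-\frac13\sum_a(is^a_x)^2$ lies between $|U|/4$ and $|U|/2$. We keep $\frac{|U|}4q_x^2$ as the first term of \eqref{class}, put the terms $(iq_x\pm iq_y)^2$ in $\Psi$, and put everything else in $\Phi$. After division by a constant depending on $U$ and $R$, the Hamiltonian has the form \eqref{class}, with $\lambda\le\lambda_0$ if $v_0$ is small. \qed

\medskip
\noindent{\bf Remark.} Theorem \ref{gen} also applies to the spinning version of the model of \cite{BM}, with interaction $-g\sum_{x,y}v(x-y)n_xn_y$, for every $g>0$ and every even finite range $v$ with $\hat v>0$. Indeed $\hat v-\min\hat v$ is the squared modulus of a trigonometric polynomial with real coefficients, by the Fej\'er--Riesz theorem. The interaction is thus an on-site attraction minus a sum of squares of local real combinations of the $n_x$.

\medskip
From now on $C$ denotes constants which depend only on $u$, $R$ and on the smooth profiles that we use.

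\subsection{Gaussian representation}

Let $\rho$ be the state given by the normalized projection on the ground states. For a continuous field $\vec b_x(t)$, $0\le t\le T$, define
\[
\partial_t\UU_b(t)=\big[-K+i\vec s(\vec b(t))\big]\UU_b(t),\qquad \UU_b(0)=1,\qquad
\|b\|^2=\int_0^T\sum_x|\vec b_x(t)|^2dt .
\]
Item 1 of the next lemma is a form of the bound of Kubo and Kishi \cite{KK}. The positivity on which it rests is the one used in quantum Monte Carlo simulations \cite{WZ}.

\begin{lemma}\label{gauss}
Let $H=\frac u2\sum_x|\vec s_x|^2+A-\sum_\alpha B_\alpha^2$ be self-adjoint, with $A$ and $B_\alpha$ quaternionic.
\begin{enumerate}
\item For every real $\vec b$,
\begin{equation}\label{kk}
K+\vec s(\vec b)\ge-\frac1{2u}\sum_x|\vec b_x|^2 .
\end{equation}
\item Let $G$ be a product of on-site spin rotations and let $F(b)=\rho(G\,\UU_b(T))$. For real time dependent $b$ we have $0\le F(b)\le1$ and
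\begin{equation}\label{harnack}
F(b)^2\le e^{\|b\|^2/u}\rho(G).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
If $M_1,\dots,M_n$ are quaternionic, with matrices $m_1,\dots,m_n$, then
\begin{equation}\label{det}
\Tr\,e^{M_1}\cdots e^{M_n}=\det(1+e^{m_1}\cdots e^{m_n})\ge0 .
\end{equation}
In fact the matrix in the determinant commutes with an antiunitary operator of square $-1$. Its non real eigenvalues therefore come in conjugate pairs, and its real eigenvalues have even algebraic multiplicity. Note that $G$ is the exponential of a quaternionic operator.

Let $\phi^a_x$ and $\xi_\alpha$ be independent centered Gaussian variables, with variances $u\e$ and $2\e$ respectively. Then
\[
\mathbb E\exp\Big[-\e A+\sum_\alpha\xi_\alpha B_\alpha+i\vec s(\vec\phi+\e\vec b)\Big]=1-\e\big[H-i\vec s(\vec b)\big]+O(\e^2).
\]
Take $\beta$ a multiple of $T$, and use independent copies of these variables in each time step of length $\e$. By the product formula, $Z(b)=\Tr[e^{-(\beta-T)K}G\,\UU_b(T)]$ is the limit as $\e\to0$ of
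\begin{equation}\label{shift}
\mathbb E\,W(\phi+\e b,\xi)=e^{-\frac\e{2u}\sum b\cdot b}\;\mathbb E\Big[W(\phi,\xi)\,e^{\frac1u\sum b\cdot\phi}\Big].
\end{equation}
The sums run over sites and time steps, and $W$ is a positive constant times a trace of the form \eqref{det}. Thus $W\ge0$ for real arguments. Since $W$ is entire and of exponential growth, \eqref{shift} also holds for complex $b$.

For item 1, take $G=1$, $T=\beta$ and the constant field $i\vec b$. Then \eqref{shift} gives $\Tr\,e^{-\beta(K+\vec s(\vec b))}\le e^{\beta\sum|\vec b_x|^2/2u}\,\Tr\,e^{-\beta K}$, and we let $\beta\to\infty$.

For real $b$, \eqref{shift} and the Schwarz inequality give $Z(b)\ge0$ and $Z(b)^2\le e^{\|b\|^2/u}Z(0)Z(2b)$. Dividing by the partition function and letting $\beta\to\infty$, we get the same relations for $F$. Finally $F(0)=\rho(G)$, and $\|\UU_b\|\le1$ for every real $b$ because $K\ge0$.
\end{proof}

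\subsection{Unwinding the twist}

Fix a smooth non decreasing $f$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a function $\theta$ on $\R$ and integers $\ell\ge1$ and $j$, we set
\[
\theta_{\ell,j}(x)=\theta(x/\ell-j),\qquad\theta_\ell=\theta_{\ell,0},\qquad h_{\ell,j}=q(f_{\ell,j}),\qquad h_\ell=h_{\ell,0}.
\]
Since the $q_x$ are integers, the twist $e^{2\pi ih_\ell}$ depends only on the $q_x$ with $0<x<\ell$. Translation by $x$ is denoted by $\tau_x$.

Let $\theta^0$ be smooth, supported in $[-1,2]$ and equal to $\pi/2$ on $[0,1]$. For $0\le\zeta\le1$ define the $SU(2)$ valued function
\begin{equation}\label{homotopy}
g_\zeta=e^{i\pi f\sigma^3}\,e^{i\zeta\theta^0\sigma^1}\,e^{-i\pi f\sigma^3}\,e^{-i\zeta\theta^0\sigma^1}.
\end{equation}
Outside $[0,1]$ we have $e^{i\pi f\sigma^3}=\pm1$, so that $g_\zeta=1$ there. Moreover $g_0=1$ and $g_1=e^{2\pi if\sigma^3}$, because $\sigma^1$ anticommutes with $\sigma^3$.

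Set $\theta^1=\theta^0\cos2\pi f$ and $\theta^2=-\theta^0\sin2\pi f$. For $\zeta=1$ the first three factors in \eqref{homotopy} equal $e^{i(\theta^1\sigma^1+\theta^2\sigma^2)}$. Hence
\[
e^{2\pi ih_\ell}=e^{is^1(\theta^1_\ell)+is^2(\theta^2_\ell)}\,e^{-is^1(\theta^0_\ell)} .
\]
For self-adjoint $A,B$ and any vector $\xi$ one has $\|(e^{iA}e^{-iB}-1)\xi\|\le\|A\xi\|+\|B\xi\|$. We obtain the operator inequality
\begin{equation}\label{sinbound}
\sin^2(\pi h_{\ell,j})\le s^1(\theta^0_{\ell,j})^2+s^1(\theta^1_{\ell,j})^2+s^2(\theta^2_{\ell,j})^2 .
\end{equation}

The following lemma is the central point of the paper. It allows for a small quadratic perturbation, which will be needed in section 3.

\begin{lemma}\label{twist}
There is $z_0>0$, depending only on $u$ and $R$, with the following property. Let $X=\sum_{y=0}^nc_yq_0q_y$ with real $c_y$, and let $X_\Lambda$ be the sum of the translates of $X$ supported in $\Lambda$. Let $H_\Lambda$ be as in \eqref{class} with $\lambda=0$. For every $\ell$ there is $\eta_0>0$, independent of $\Lambda$ and $\Phi$, such that for $0\le\eta\le\eta_0$ the ground state $\rho$ of $H_\Lambda-\eta X_\Lambda$ satisfies
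\begin{equation}\label{z0}
\rho\big(\tau_x\cos2\pi h_\ell\big)\ge z_0\qquad\hbox{for all }x .
\end{equation}
\end{lemma}

\begin{proof}
We may take $x=0$. In this proof $K$ is $H_\Lambda-\eta X_\Lambda$ minus its lowest eigenvalue. For small $\eta$, the operator $\frac u4\sum|\vec s_y|^2-\eta X_\Lambda$ is a non negative quadratic form in the $q_y$. It is thus of the form $-\sum_\alpha(iq(c_\alpha))^2$ with real $c_\alpha$, and Lemma \ref{gauss} applies with $u/2$ in place of $u$.

Let $G_\zeta$ be the unitary operator which rotates the spin at each site $y$ by $g_\zeta(y/\ell)$. We claim that, for $\eta$ small depending on $\ell$ and $X$,
\begin{equation}\label{cost}
\rho(G_\zeta^*KG_\zeta)\le C_1/\ell ,
\end{equation}
where $C_1$ depends only on $R$. The left side equals $\rho(G_\zeta^*KG_\zeta-K)$, and the on-site terms do not contribute. The contribution of $\eta X_\Lambda$ is less than $1/\ell$ for small $\eta$. Only $O(\ell)$ of the terms $\Phi_y$ are affected by $G_\zeta$. By the global invariance of $\Phi_y$, we can replace $g_\zeta(y'/\ell)$ on its support by $g_\zeta(y/\ell)^{-1}g_\zeta(y'/\ell)=e^{i\vec\alpha_{y'}\cdot\vec\sigma}$, with $|\vec\alpha_{y'}|=O(1/\ell)$. Therefore
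\[
G_\zeta^*\Phi_yG_\zeta-\Phi_y=-i[\vec s(\vec\alpha),\Phi_y]+O(\ell^{-2}).
\]
The state $\rho$ is invariant under the rotations by $\pi$ around the three axes, and one of these changes the sign of $[s^a_{y'},\Phi_y]$. The commutator thus has zero expectation, and \eqref{cost} follows.

Set $T=\ell/2C_1$, and define the real field $b$ by $\partial_tG_{t/T}=i\vec s(\vec b(t))G_{t/T}$. It is supported on at most $\ell$ sites and is of size $O(1/T)$. Hence $\|b\|^2\le C_2$, with $C_2$ independent of $\ell$. The operator $V(t)=G_{t/T}^*\,\UU_b(t)$ satisfies
\[
\partial_tV=-K_tV,\qquad K_t=G_{t/T}^*KG_{t/T}\ge0,\qquad V(0)=1 .
\]
From $\partial_t\rho(V^*V)=-2\rho(V^*K_tV)$ we get $\int_0^T\rho(V^*K_tV)dt\le1/2$. By the Schwarz inequality and \eqref{cost},
\[
|1-\rho(V(T))|\le\int_0^T\rho(K_t)^{1/2}\rho(V^*K_tV)^{1/2}dt\le\Big(\frac{TC_1}{2\ell}\Big)^{1/2}=\frac12 .
\]
Now $\rho(V(T))$ is the quantity $F(b)$ of Lemma \ref{gauss} for $G=G_1^*=e^{-2\pi ih_\ell}$. By \eqref{harnack}, $\rho(G)$ is real and at least $z_0=\frac14e^{-2C_2/u}$.
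\end{proof}

\subsection{Dressed variables}

A {\it local function} is a bounded real function on $\Z^\Z$ which depends on finitely many coordinates. We identify it with the corresponding function of the commuting operators $q_x$. Constants which depend on a local function $w$ are denoted by $C_w$ or $O_w(1)$.

Let $\MM$ be the finite set of non zero $m\in\Z^\Z$ supported in $[0,R]$, with $|m_y|\le2$ and $\sum_ym_y=0$. A {\it move} is a pair $(x,m)\in\Z\times\MM$; it sends $q$ to $q+\tau_xm$. We set
\[
\nabla_{x,m}F(q)=F(q+\tau_xm)-F(q),\qquad\Gamma(F)=\sum_{x,m}(\nabla_{x,m}F)^2 .
\]
Let $P_q$ be the joint spectral projections of the $q_x$. The block $P_{q'}(\Phi_x+\Psi_x)P_q$ has norm at most $2$, and it vanishes unless $q'=q$ or $q'-q\in\tau_x\MM$. Consequently, for a real symmetric kernel $k$ vanishing on the diagonal,
\begin{equation}\label{schur}
\pm\sum_{q,q'}k(q,q')P_qKP_{q'}\le2\sum_{x,m}|k(q,q+\tau_xm)| ,
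\end{equation}
where the right side is a function of the operators $q_x$.

Given a local function $w$, define for $m\in\MM$
\[
p_m=\sum_yy\,m_y,\qquad(\partial w)_m=\sum_z\nabla_{0,m}\tau_zw,\qquad
\gamma(w)=\sum_{m\in\MM}\big(p_m+(\partial w)_m\big)^2 .
\]
The sum over $z$ is finite, so $\gamma(w)$ is a local function. It is convex in $w$. For a smooth $\theta$ with $\theta'$ supported in $[-1,2]$, we introduce the {\it dressed variables}
\begin{equation}\label{dressed}
Y_j=q(\theta_{\ell,j})+\frac1\ell\sum_x\theta'(x/\ell-j)\,\tau_xw .
\end{equation}
By Taylor's formula,
\begin{equation}\label{taylor}
\nabla_{x,m}Y_j=\frac1\ell\,\theta'(x/\ell-j)\,\tau_x\big(p_m+(\partial w)_m\big)+O_w(\ell^{-2}).
\end{equation}
The left side vanishes unless $x$ is within distance $C_w$ of the support of $\theta'(\cdot/\ell-j)$. Therefore
\begin{equation}\label{gammaY}
\ell\,\Gamma(Y_j)\le\frac C\ell\sum_{x=(j-1)\ell+1}^{(j+2)\ell}\tau_x\gamma(w)+\frac{C_w}\ell .
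\end{equation}

The next lemma is an uncertainty principle. If $Y_j$ can be measured at a small cost in energy, then \eqref{kk} forces it to be small.

\begin{lemma}\label{unc}
Let $\theta$ be smooth and supported in $[-1,2]$, and let $\ell$ be large enough, depending on $w$. For every $\delta>0$ and every finite $J\subset\Z$,
\begin{equation}\label{unceq}
\sum_{j\in J}q(\theta_{\ell,j})^2\le C\ell K+(\delta^2+C\lambda\ell^2)|J|
+\sum_{j\in J}\Big[\frac{C\ell}{\delta^2}\Gamma(Y_j)+\big(Y_j-q(\theta_{\ell,j})\big)^2\Big],
\end{equation}
with $C$ independent of $w$. The same holds if $q$ is replaced everywhere by $s^1$ or by $s^2$.
\end{lemma}

\begin{proof}
For $y\in\R^J$ set $\chi_y=\prod_{j\in J}(2\pi\delta^2)^{-1/4}e^{-(Y_j-y_j)^2/4\delta^2}$, so that $\int\chi_y^2dy=1$. The map $A\mapsto\int\chi_yA\chi_ydy$ multiplies $P_qAP_{q'}$ by
\[
\exp\Big[-\sum_j(Y_j(q)-Y_j(q'))^2/8\delta^2\Big].
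\]
We estimate its effect on the terms $\Phi_x$ as in \eqref{schur}. It changes at most $C\ell|J|$ of the terms $\Psi_x$, each by at most $2\lambda$ in norm. Hence
\begin{equation}\label{ims}
\int\chi_yK\chi_y\,dy\le K+\frac1{4\delta^2}\sum_{j\in J}\Gamma(Y_j)+C\lambda\ell|J| .
\end{equation}
There is a constant $C_3$ such that $\sum_x(\sum_jy_j\theta_{\ell,j}(x))^2\le C_3\ell\sum_jy_j^2$. Put $c=u/C_3\ell$, and use \eqref{kk} with the field $-c\sum_jy_j\theta_{\ell,j}$ in the third direction. This gives
\[
K\ge c\sum_j\Big[y_jq(\theta_{\ell,j})-\frac12y_j^2\Big].
\]
We multiply on both sides by $\chi_y$ and integrate. Since $\int\chi_y^2y_jdy=Y_j$ and $\int\chi_y^2y_j^2dy=Y_j^2+\delta^2$, we find
\[
\int\chi_yK\chi_y\,dy\ge\frac c2\sum_j\Big[q(\theta_{\ell,j})^2-\big(Y_j-q(\theta_{\ell,j})\big)^2-\delta^2\Big].
\]
Together with \eqref{ims}, this proves \eqref{unceq}. We did not use that $\Psi_x$ commutes with $Q$, so the last statement follows by a global rotation.
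\end{proof}

\section{The twist operator: vanishing of the stiffness}

We now look for a single local function $w$ such that $\gamma(w)$ and $w^2$ are small in all states of low energy density. Lemma \ref{twist} concerns only particular ground states, and part of the work consists in passing from these to all the others. We take $\lambda=0$ until Lemma \ref{finite}.

\subsection{Invariant ground states}

To obtain uniformity in the couplings, we treat them as classical variables. Let $\mathcal J$ be the compact space of all admissible sequences $(\Phi_x)_{x\in\Z}$. By the Jordan--Wigner transformation, all the operators of this section are local operators of a chain with state space $\mathbb C^4$ at each site. We regard them as elements of the $C^*$-algebra
\[
\mathfrak A=C(\mathcal J)\otimes\bigotimes_{x\in\Z}M_4(\mathbb C).
\]
Translations act on both factors. Let $\mathcal S$ be the set of translation invariant states of $\mathfrak A$; it is convex, weak-$*$ compact and metrizable. We shall use three standard facts.

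\begin{enumerate}
\item[(a)] The extreme points of $\mathcal S$ are ergodic, because the translations are asymptotically abelian \cite[section 4.3]{BR}. For such an $\omega$ the law of $(q_x)$ is an ergodic measure. By the mean ergodic theorem, $\ell^{-1}\sum_x\varphi(x/\ell)\tau_xF\to\omega(F)\int\varphi$ in $L^2$, for every square integrable function $F$ of $q$ and every $\varphi\in C^\infty_c(\R)$.
\item[(b)] Consider a uniformly bounded sequence of continuous affine functions on a metrizable compact convex set. If it tends to zero at all extreme points, then it tends to zero at all points. This follows from Choquet's theorem \cite{Ph} and dominated convergence.
\item[(c)] If a uniformly bounded sequence of continuous functions on a compact metric space tends to zero pointwise, then suitable finite convex combinations tend to zero uniformly. This is Mazur's lemma.
\end{enumerate}

If an interval $\Lambda$ is cut at $n$ places into intervals $I_i$, at most $Rn$ terms of \eqref{class} are removed. Thus, for any $\lambda\le1$,
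\begin{equation}\label{cut}
\Big\|K_\Lambda-\sum_iK_{I_i}\Big\|\le4Rn .
\end{equation}
Write $K_M=K_{[1,M]}\in\mathfrak A$. Cutting $[1,M]$ into intervals of length $n$ and averaging over the position of the cuts, we get
\begin{equation}\label{average}
\Big\|\frac{K_M}M-\frac1M\sum_{x=1}^M\tau_x\frac{K_n}n\Big\|\le C\Big(\frac1n+\frac nM\Big).
\end{equation}
For $\omega\in\mathcal S$ the limit $e(\omega)=\lim\omega(K_n)/n$ therefore exists, and $|\omega(K_n)-ne(\omega)|\le C$. The function $e$ is continuous, affine and non negative. Hence
\[
\GG=\{\omega\in\mathcal S:\ e(\omega)=0\}
\]
is a closed face of $\mathcal S$. It is invariant under global spin rotations.

Given any sequence of states $\rho_M$, we call {\it averaged limit} a limit point $\omega$ of $M^{-1}\sum_{x=1}^M\rho_M\circ\tau_x$. It belongs to $\mathcal S$. By \eqref{average}, $e(\omega)=\lim\rho_M(K_M)/M$ along the corresponding subsequence.

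Let $\Sigma(\omega)=(\omega(q_0q_y))_{y\ge0}$ be the 2-point function of the variables $q_x$, and let
\[
\GG_+=\{\omega\in\GG:\ \omega(\cos2\pi h_\ell)\ge z_0\ \hbox{ for all }\ell\}.
\]

\begin{lemma}\label{same}
$\Sigma(\GG_+)=\Sigma(\GG)$.
\end{lemma}

\begin{proof}
The set $\Sigma(\GG_+)$ is compact and convex in $\R^{\mathbb N}$. By the Hahn--Banach theorem it is enough to prove the following: for every $\omega\in\GG$ and every $X$ as in Lemma \ref{twist}, there is $\omega_+\in\GG_+$ with $\omega_+(X)\ge\omega(X)$.

Let $X_M=X_{[1,M]}$ and $\eta=M^{-1/2}$. We have
\[
\omega(K_M-\eta X_M)\le C-\eta(M-n)\omega(X).
\]
There is thus a choice of $\Phi\in\mathcal J$ for which the ground state $\rho_M$ of $K_M-\eta X_M$ satisfies the same inequality. Since $K_M\ge0$, this implies
\[
\rho_M(X_M)\ge(M-n)\omega(X)-CM^{1/2},\qquad\rho_M(K_M)\le C+2\|X\|M^{1/2}.
\]
Extend $\rho_M$ to $\mathfrak A$ by evaluating the couplings at $\Phi$ and leaving the other sites empty. Any averaged limit $\omega_+$ has $e(\omega_+)=0$ and $\omega_+(X)\ge\omega(X)$. Since $\eta\to0$, Lemma \ref{twist} applies to each fixed $\ell$ for $M$ large, and so $\omega_+\in\GG_+$.
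\end{proof}

\subsection{The stiffness}

We define the {\it stiffness} of $\omega\in\mathcal S$ as
\[
D(\omega)=\inf_w\omega(\gamma(w)),
\]
the infimum being over local functions. This has the form of the variational formula for a diffusion coefficient, see for instance \cite{KV}, and it plays the role of the Drude weight. The twist provides a natural trial function,
\[
w_\ell=-\frac1{2\pi}\sin2\pi h_\ell .
\]
We have $\nabla_{0,m}\tau_{-z}h_\ell=\ell^{-1}f'(z/\ell)p_m+O(\ell^{-2})$, and only $O(\ell)$ values of $z$ contribute. Hence, uniformly in $q$,
\begin{equation}\label{dw}
(\partial w_\ell)_m=-p_m\,\bar c_\ell+O(1/\ell),\qquad
\bar c_\ell=\frac1\ell\sum_zf'(z/\ell)\,\tau_{-z}\cos2\pi h_\ell .
\end{equation}

\begin{lemma}\label{dich}
Let $\omega$ be an extreme point of $\GG$ such that $\omega(\cos2\pi h_\ell)$ does not tend to zero. Then $D(\omega)=0$. Moreover $\omega(q(\theta_\ell)^2)\to0$ for every smooth $\theta$ supported in $[-1,2]$.
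\end{lemma}

\begin{proof}
Since $\GG$ is a face of $\mathcal S$, the state $\omega$ is ergodic. Consider the real Hilbert space of $\R^\MM$ valued functions of $q$ which are square integrable with respect to $\omega$. Let $g$ be the element of minimal norm in the closure of the affine space $\{p+\partial w\}$. Then $g$ is orthogonal to every $\partial w$, and $\omega(g\cdot p)=\omega(g\cdot g)=D(\omega)$. By \eqref{dw}, translation invariance and (a),
\begin{align*}
0=-\omega(g\cdot\partial w_\ell)
&=\omega\Big(\cos(2\pi h_\ell)\,\frac1\ell\sum_zf'(z/\ell)\,\tau_z(g\cdot p)\Big)+o(1)\\
&=D(\omega)\,\omega(\cos2\pi h_\ell)+o(1)
\end{align*}
as $\ell\to\infty$. Thus $D(\omega)=0$.

Next apply \eqref{unceq} on $[1,M]$, taking for $J$ the set of all $j$ whose terms are supported in $[1,M]$. Take the expectation in $\omega$, divide by $|J|$ and let $M\to\infty$. The term containing $K_M$ disappears because $e(\omega)=0$. Using \eqref{gammaY} we find
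\begin{equation}\label{sigma}
\omega(q(\theta_\ell)^2)\le\delta^2+\frac C{\delta^2}\Big[\omega(\gamma(w))+\frac{C_w}\ell\Big]
+\omega\Big(\Big[\frac1\ell\sum_x\theta'(x/\ell)\tau_xw\Big]^2\Big).
\end{equation}
The last term tends to zero by (a), since $\int\theta'=0$. We let $\ell\to\infty$, then take the infimum over $w$, and finally let $\delta\to0$.
\end{proof}

\begin{lemma}\label{all}
For every $\e>0$ there is a local function $w$, vanishing at $q=0$, such that $\omega(\gamma(w)+w^2)<\e$ for all $\omega\in\GG$.
\end{lemma}

\begin{proof}
Fix a smooth $\theta$ supported in $[-1,2]$. The numbers $\omega(q(\theta_\ell)^2)$ are continuous affine functions of $\Sigma(\omega)$. They are uniformly bounded on $\Sigma(\GG)$ by \eqref{sigma} with $w=0$, whose proof did not use ergodicity.

Let $k$ be an extreme point of $\Sigma(\GG)$. The set $\mathcal F=\{\omega\in\GG:\Sigma(\omega)=k\}$ is a closed face of $\GG$, and by Lemma \ref{same} it meets $\GG_+$. By (b), $\mathcal F$ has an extreme point $\omega'$ for which $\omega'(\cos2\pi h_\ell)$ does not tend to zero. Lemma \ref{dich} applies to $\omega'$, so our affine functions tend to zero at $k$. A second use of (b), now on $\Sigma(\GG)$, shows that
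\[
\omega(q(\theta_\ell)^2)\to0\qquad\hbox{for all }\omega\in\GG .
\]

Since $\GG$ is rotation invariant, the same is true for $s^1$ and $s^2$. By \eqref{sinbound}, $\omega(\sin^2\pi h_\ell)\to0$ on $\GG$. Now $w_\ell^2\le\sin^2\pi h_\ell$, and \eqref{dw} gives
\[
\omega(\gamma(w_\ell))\le C\omega\big((1-\bar c_\ell)^2\big)+C/\ell\le C\omega(\sin^2\pi h_\ell)+C/\ell .
\]
The uniformly bounded functions $\omega\mapsto\omega(\gamma(w_\ell)+w_\ell^2)$ thus tend to zero pointwise on $\GG$. By (c), a finite convex combination of them is smaller than $\e$ on all of $\GG$. Since $\gamma(w)+w^2$ is convex in $w$, we can take for $w$ the same convex combination of the $w_\ell$.
\end{proof}

\subsection{Return to finite chains}

We define the block averages
\[
Z_j=\frac1\ell\sum_{x=j\ell+1}^{(j+1)\ell}\tau_x\big(\gamma(w)+w^2\big).
\]

\begin{lemma}\label{finite}
For every $\e>0$ there are a local function $w$ with $w(0)=0$ and numbers $\nu,\ell_1,\lambda_1>0$ with the following property. For all $\ell\ge\ell_1$, all Hamiltonians \eqref{class} with $\lambda\le\lambda_1$, and all finite $J\subset\Z$,
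\begin{equation}\label{Zbound}
\sum_{j\in J}Z_j\le\e|J|+\frac\nu\ell K .
\end{equation}
The same holds with $q$ replaced by $s^1$ or $s^2$.
\end{lemma}

\begin{proof}
Take $w$ from Lemma \ref{all}, with $\e/3$ in place of $\e$. The function $e$ has a positive minimum on the compact set of $\omega\in\mathcal S$ for which $\omega(\gamma(w)+w^2)\ge\e/3$, if this set is not empty. There is therefore $\nu$ such that
\[
\omega(\gamma(w)+w^2)\le\e/3+\nu e(\omega)\qquad\hbox{for all }\omega\in\mathcal S .
\]
It follows that, for $\lambda=0$ and all large $\ell$, the inequality $Z_0\le\e/2+\nu K_\ell/\ell$ holds in $\mathfrak A$. Otherwise there would be states $\rho_\ell$ violating it for a sequence $\ell\to\infty$, and an averaged limit would contradict the previous bound.

Adding the terms $\Psi_x$ changes $K_\ell$ by at most $2\lambda\ell$ in norm. Moreover, if $I_j=[j\ell+1,(j+1)\ell]$, then \eqref{cut} gives $\sum_{j\in J}K_{I_j}\le K+8R|J|$. Hence
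\[
\sum_{j\in J}Z_j\le\Big(\frac\e2+2\nu\lambda+\frac{8R\nu}\ell\Big)|J|+\frac\nu\ell K ,
\]
which proves \eqref{Zbound}. Only the norm of $\Psi_x$ was used, so the last statement follows by a global rotation.
\end{proof}

\section{Contour expansion: the insulating phase}

\subsection{Block heights}

Let $\tilde h_j$ be the dressed variable \eqref{dressed} with $\theta=f$. We call it the {\it height} of the block $j$. Since $w(0)=0$, it equals $Q$ for blocks far to the left of $\Lambda$ and $0$ for blocks far to the right. Define
\[
W_j=\dist(\tilde h_j,\Z)+|\tilde h_{j+1}-\tilde h_j| .
\]

\begin{lemma}\label{heights}
There is $C_0$, depending only on $u$ and $R$, with the following property. For every $\e\in(0,1)$ one can choose $w$, $\ell$ and $\lambda_0>0$ so that, for $\lambda\le\lambda_0$ and all finite $J\subset\Z$,
\begin{align}
\sum_{j\in J}W_j^2&\le\e|J|+C_0\ell K,\label{pot}\\
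\sum_{j\in J}\Gamma(\tilde h_j)&\le\frac\e\ell|J|+\e K .\label{kin}
\end{align}
Moreover each move changes at most three heights, each by at most $\e$.
\end{lemma}

\begin{proof}
Take $w$ from Lemma \ref{finite}, with a parameter $\e_1\in(0,1)$ to be chosen. Let $\theta^3(y)=f(y)-f(y-1)$, and let $\theta$ be one of $f,\theta^0,\theta^1,\theta^2,\theta^3$. By \eqref{gammaY} and the Schwarz inequality,
\[
\ell\,\Gamma(Y_j)+\big(Y_j-q(\theta_{\ell,j})\big)^2\le C(Z_{j-1}+Z_j+Z_{j+1})+C_w/\ell .
\]
Fix $\ell$ large enough, depending on $w$, $\nu$ and $\e_1$, and then $\lambda_0\le\min(\lambda_1,\e_1/\ell^2)$. By \eqref{Zbound},
\begin{equation}\label{five}
\sum_{j\in J}\Big[\ell\,\Gamma(Y_j)+\big(Y_j-q(\theta_{\ell,j})\big)^2\Big]\le C\e_1(|J|+\ell K),
\end{equation}
and the same holds for $s^1$ and $s^2$. For $\theta=f$ this gives \eqref{kin}, provided $\e_1$ is small.

Inserting \eqref{five} in \eqref{unceq} with $\delta^2=\sqrt{\e_1}$, we obtain
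\begin{equation}\label{smooth}
\sum_{j\in J}s^a(\theta^i_{\ell,j})^2\le C\sqrt{\e_1}\,|J|+C\ell K,\qquad a=1,2,3,\quad i=0,1,2,3 .
\end{equation}
On the other hand, $h_{\ell,j}-h_{\ell,j+1}=q(\theta^3_{\ell,j})$, so that
\[
W_j^2\le C\Big[\sin^2\pi h_{\ell,j}+q(\theta^3_{\ell,j})^2+(\tilde h_j-h_{\ell,j})^2+(\tilde h_{j+1}-h_{\ell,j+1})^2\Big].
\]
Now \eqref{pot} follows, for small $\e_1$, from \eqref{sinbound}, \eqref{five} and \eqref{smooth}. The constants in these estimates do not depend on $w$. The last statement follows from \eqref{taylor} for $\ell$ large.
\end{proof}

The next bound is proved by the method of exponential weights, in the form due to Davies \cite{Da}.

\begin{lemma}\label{semi}
Let $r=30$ and $T=8r^2C_0\ell$. If $\e$ in Lemma \ref{heights} is small enough, depending only on $C_0$, the following holds. For every finite $J$ and all real $|\alpha_j|\le r$, the operators $F=\sum_{j\in J}\alpha_j\tilde h_j$ and $V=\sum_{j\in J}W_j$ satisfy
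\begin{equation}\label{semieq}
\big\|e^{F+rV}e^{-TK}e^{-F+rV}\big\|\le e^{|J|}.
\end{equation}
\end{lemma}

\begin{proof}
Set $F_t=F+(2t/T-1)rV$ and $\xi_t=e^{F_t}e^{-tK}e^{-F_0}\xi$, for $0\le t\le T$. Then
\begin{equation}\label{deriv}
\frac12\partial_t\|\xi_t\|^2=\Big\langle\xi_t,\Big[\frac{2r}TV-\mathrm{Re}\big(e^{F_t}Ke^{-F_t}\big)\Big]\xi_t\Big\rangle .
\end{equation}
Let $J'=J\cup(J+1)$. For every move, $|\nabla F_t|\le4r\sum_{j\in J'}|\nabla\tilde h_j|\le12r\e\le1$. Since at most three terms of the sum are non zero,
\[
\cosh\nabla F_t-1\le48r^2\sum_{j\in J'}(\nabla\tilde h_j)^2 .
\]
We use \eqref{schur} with $k(q,q')=\cosh(F_t(q)-F_t(q'))-1$, and then \eqref{kin}. This gives
\[
\mathrm{Re}\big(e^{F_t}Ke^{-F_t}\big)\ge(1-96r^2\e)K-192r^2\e|J|/\ell .
\]
From $2rW_j\le\frac14+4r^2W_j^2$ and \eqref{pot} we also get
\[
\frac{2r}TV\le\Big(\frac14+4r^2\e\Big)\frac{|J|}T+\frac12K .
\]
The ratio $T/\ell$ does not depend on $\e$. Hence, for small $\e$, the operator in square brackets in \eqref{deriv} is at most $|J|/T$. It follows that $\|\xi_T\|\le e^{|J|}\|\xi\|$.
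\end{proof}

From now on $\e$, $w$, $\ell$, $\lambda_0$ and $T$ are fixed. They depend only on $u$ and $R$.

\subsection{The gap}

We now prove Theorem \ref{gen} with $\Delta=1/T$. Let $\hat n_j$ be the integer nearest to $\tilde h_j$, with a fixed rule for ties. After a translation of $\Lambda$, there is $B$ such that $\hat n_0=Q$ and $\hat n_B=0$. Let $\Pi(n)$ be the joint spectral projections of $\hat n_0,\dots,\hat n_B$, and let $\Pi_{\bar q}$ be the projection on $Q=\bar q$, with $\bar q\neq0$. For $M\ge3$,
\begin{equation}\label{paths}
\Tr\,\Pi_{\bar q}e^{-MTK}=\sum_n\Tr\Big[\Pi_{\bar q}\,e^{-TK}\Pi(n_{\cdot,M-1})\cdots e^{-TK}\Pi(n_{\cdot,0})\Big].
\end{equation}
The sum is over integer configurations $n_{j,k}$ on the cylinder $\{0,\dots,B\}\times\Z/M\Z$. Only those with $n_{0,k}=\bar q$ and $n_{B,k}=0$ for all $k$ contribute. The terms of the sum are in general complex, so we cannot use a union bound. Instead we partition the configurations exactly.

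\medskip
\noindent{\it Contours.} Orient the edges of the cylinder toward increasing $j$ ({\it horizontal} edges) or increasing $k$ ({\it vertical} edges), and let $\nabla_en$ be the increment of $n$ along $e$. An edge is {\it broken} if $\nabla_en\ne0$. Two edges are {\it adjacent} if they belong to a common plaquette. Let $E_*$ be the set of the $B$ horizontal edges in the row $k=0$. The {\it contour} $\mathsf C$ of $n$ is the union of those connected components of the set of broken edges which meet $E_*$. We record it together with the increments $d_e=\nabla_en\neq0$, $e\in\mathsf C$.

The broken edges of any plaquette either all belong to $\mathsf C$ or all lie outside it. Thus $d$, extended by zero, has zero circulation around every plaquette. It also vanishes on the vertical edges of the two boundary columns. The sum of $d_e$ over the horizontal edges of a row is therefore the same for all rows, and for the row $k=0$ it equals $-\bar q$. We conclude that
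\begin{equation}\label{flux}
|d|:=\sum_{e\in\mathsf C}|d_e|\ge M|\bar q| .
\end{equation}

\medskip
\noindent{\it The weight of a contour.} Let $(\mathsf C,d)$ be the contour of some contributing configuration. Let $\partial\mathsf C$ be the set of edges outside $\mathsf C$ which are adjacent to an edge of $\mathsf C$ or belong to $E_*$, and set $d_e=0$ on $\partial\mathsf C$. A configuration has contour $(\mathsf C,d)$ if and only if $\nabla_en=d_e$ on $\mathsf C\cup\partial\mathsf C$. Let $\mathsf w(\mathsf C,d)$ be the sum of the corresponding terms of \eqref{paths}. We impose each of these conditions through the identity
\[
\mathbf 1(\nabla_en=d_e)=\int_0^{2\pi}\frac{d\varphi_e}{2\pi}\,e^{(i\varphi_e+\alpha_e)(\nabla_en-d_e)},
\]
with $\alpha_e=10\,\mathrm{sign}(d_e)$ on $\mathsf C$ and $\alpha_e=0$ on $\partial\mathsf C$. The sum over $n$ is now free, and it gives
\begin{equation}\label{weight}
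|\mathsf w(\mathsf C,d)|\le e^{-10|d|}\sup_\varphi\Big|\Tr\Big[\Pi_{\bar q}\,S_{M-1}O_{M-1}\cdots S_0O_0\Big]\Big|,\qquad
S_k=e^{F_k}e^{-TK}e^{-F_k+A_k}.
\end{equation}
Here the $O_k$ are unitary functions of the $\hat n_j$, depending on $\varphi$. The operator $F_k$ is the sum of $\alpha_e\hat n_j$ over the vertical edges $e\in\mathsf C$ starting at a point $(j,k)$. The operator $A_k$ is the sum of $\alpha_e(\hat n_{j+1}-\hat n_j)$ over the horizontal ones.

Let $J_k$ consist of $j$ and $j+1$ for all $j$ such that an edge of $\mathsf C$ starts at $(j,k)$, so that $\sum_k|J_k|\le2|\mathsf C|$. Let $V=\sum_{j\in J_k}W_j$, and let $F$ be obtained from $F_k$ by replacing $\hat n_j$ with $\tilde h_j$. Since $|\hat n_j-\tilde h_j|\le W_j$ and $|\hat n_{j+1}-\hat n_j|\le W_j+W_{j+1}$, we have
\[
|F_k-F|\le10V,\qquad|A_k|\le20V .
\]
All these operators commute. Thus $S_k$ is obtained from the operator in \eqref{semieq} by multiplying on both sides by contractions, and $\|S_k\|\le e^{|J_k|}$. The Fock space has dimension $4^{|\Lambda|}$, so \eqref{flux} and \eqref{weight} give
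\begin{equation}\label{peierls}
|\mathsf w(\mathsf C,d)|\le4^{|\Lambda|}\,e^{-M|\bar q|}\,e^{2|\mathsf C|-9|d|}.
\end{equation}

\medskip
\noindent{\it The sum over contours.} If consecutive edges of $E_*$ are also declared adjacent, then $\mathsf C\cup E_*$ is connected in a graph of degree at most $8$. In such a graph the number of connected sets of size $m$ containing a given element is at most $64^{m-1}$, as one sees by walking around a spanning tree. The number of sets $\mathsf C$ with $m$ edges is therefore at most $2^B64^{m+B}$. Since
\[
64\,e^2\sum_{d\in\Z\setminus\{0\}}e^{-9|d|}<\frac12 ,
\]
summing \eqref{peierls} we obtain
\[
\Tr\,\Pi_{\bar q}e^{-MTK}\le2\cdot4^{|\Lambda|}\,128^B\,e^{-M|\bar q|}.
\]
The prefactor does not depend on $M$. Letting $M\to\infty$, we find that $K\ge|\bar q|/T$ on the subspace $Q=\bar q$. This proves Theorem \ref{gen}, and with it items 1 and 2 of Theorem \ref{main}. \qed

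\subsection{Decay of the 2-point Schwinger function}

It remains to prove item 3. We follow \cite{HK,NS}, observing that their argument needs a gap only in the sectors reached by the observables.

Let $A$ and $B$ be the two operators appearing in the correlation, located at distance $d$ from each other. We first check that $A\Omega$ and $A^*\Omega$ lie in the spectral subspace $K\ge\Delta$. For fermionic operators this follows at once from \eqref{mott} or \eqref{le}. For the density with $v=0$, we pass to the representation \eqref{class}, in which $n_x-1$ becomes $q_x$ and $\lambda=0$. By rotation invariance and Theorem \ref{gen}, all ground states are singlets, and $K\ge2\Delta$ on the states of total spin one. The vector $q_x\Omega$ is such a state.

In particular, for $x_0\ge0$,
\begin{equation}\label{timedecay}
|\langle\Omega,Ae^{-x_0K}B\Omega\rangle|\le e^{-\Delta x_0}.
\end{equation}
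Suppose now $d\ge1$. Let $c(t)$ be the expectation in $\Omega$ of the anticommutator (for fermions) or commutator (for densities) of $e^{itK}Ae^{-itK}$ with $B$. The Lieb--Robinson bound for bounded finite range interactions \cite{HK} states that
\begin{equation}\label{lr}
|c(t)|\le Ce^{-d}(e^{\bar v|t|}-1),
\end{equation}
with $C$ and $\bar v$ depending only on $U$ and $R$. We can write $c(t)=\int e^{-itE}\mu(dE)$, where $\mu$ is a complex measure of total variation at most $2$, supported in $|E|\ge\Delta$. Moreover $\langle\Omega,Ae^{-x_0K}B\Omega\rangle=\int_{E>0}e^{-x_0E}\mu(dE)$. For $x_0>0$ and $\alpha>0$, define
\[
\chi(E)=\int\frac{dt}{2\pi}\,\frac{e^{-\alpha(t^2+x_0^2)}}{x_0-it}\,e^{-itE}
=e^{-\alpha x_0^2}\int_0^\infty e^{-x_0E'}\,\frac{e^{-(E-E')^2/4\alpha}}{\sqrt{4\pi\alpha}}\,dE' .
\]
Completing the square in the last integral, we see that for $|E|\ge\Delta$ and $x_0\le\Delta/4\alpha$
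\[
\big|\chi(E)-e^{-x_0E}\mathbf 1(E>0)\big|\le e^{-\Delta^2/16\alpha}.
\]
Choose $\alpha=\bar v^2/2d$. The first expression for $\chi$ and \eqref{lr} give $|\int\chi\,d\mu|\le C\sqrt d\,e^{-d/2}$. Therefore
\[
|\langle\Omega,Ae^{-x_0K}B\Omega\rangle|\le C\sqrt d\,e^{-d/2}+2e^{-\Delta^2d/8\bar v^2}
\qquad\hbox{for }0\le x_0\le\Delta d/2\bar v^2 ,
\]
where $x_0=0$ is included by continuity. For larger $x_0$, and for $d=0$, we use \eqref{timedecay}. This proves \eqref{decay} and completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{BFM} G. Benfatto, P. Falco, V. Mastropietro, {\it Universality of one-dimensional Fermi systems, I. Response functions and critical exponents}, Comm. Math. Phys. {\bf 330}, 153 (2014); arXiv:1303.3681.

\bibitem{BM} F. Bonetto, V. Mastropietro, {\it Quantum phase transition in an interacting fermionic chain}, arXiv:1406.3580.

\bibitem{BR} O. Bratteli, D. W. Robinson, {\it Operator Algebras and Quantum Statistical Mechanics 1}, 2nd ed., Springer (1987).

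\bibitem{Da} E. B. Davies, {\it Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. {\bf 109}, 319 (1987).

\bibitem{DHY} J. Ding, F. Huang, P. Yang, {\it Exponential decay for the two-dimensional Heisenberg model}, arXiv:2611.04908.

\bibitem{Gi} T. Giamarchi, {\it Quantum Physics in One Dimension}, Oxford University Press (2004).

\bibitem{Go} P. S. Goldbaum, {\it Existence of solutions to the Bethe ansatz equations for the 1D Hubbard model: finite lattice and thermodynamic limit}, Comm. Math. Phys. {\bf 258}, 317 (2005).

\bibitem{Gr} T. Grover, {\it Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states}, arXiv:2611.07400.

\bibitem{HK} M. B. Hastings, T. Koma, {\it Spectral gap and exponential decay of correlations}, Comm. Math. Phys. {\bf 265}, 781 (2006).

\bibitem{KV} C. Kipnis, S. R. S. Varadhan, {\it Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. {\bf 104}, 1 (1986).

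\bibitem{Ko} W. Kohn, {\it Theory of the insulating state}, Phys. Rev. {\bf 133}, A171 (1964).

\bibitem{KMR} C. Kopper, J. Magnen, V. Rivasseau, {\it Mass generation in the large $N$ Gross--Neveu model}, Comm. Math. Phys. {\bf 169}, 121 (1995).

\bibitem{KK} K. Kubo, T. Kishi, {\it Rigorous bounds on the susceptibilities of the Hubbard model}, Phys. Rev. B {\bf 41}, 4866 (1990).

\bibitem{Li} E. H. Lieb, {\it Two theorems on the Hubbard model}, Phys. Rev. Lett. {\bf 62}, 1201 (1989).

\bibitem{LSM} E. H. Lieb, T. Schultz, D. Mattis, {\it Two soluble models of an antiferromagnetic chain}, Ann. Phys. {\bf 16}, 407 (1961).

\bibitem{LW} E. H. Lieb, F. Y. Wu, {\it Absence of Mott transition in an exact solution of the short-range, one-band model in one dimension}, Phys. Rev. Lett. {\bf 20}, 1445 (1968).

\bibitem{LW2} E. H. Lieb, F. Y. Wu, {\it The one-dimensional Hubbard model: a reminiscence}, Physica A {\bf 321}, 1 (2003).

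\bibitem{LE} A. Luther, V. J. Emery, {\it Backward scattering in the one-dimensional electron gas}, Phys. Rev. Lett. {\bf 33}, 589 (1974).

\bibitem{NS} B. Nachtergaele, R. Sims, {\it Lieb--Robinson bounds and the exponential clustering theorem}, Comm. Math. Phys. {\bf 265}, 119 (2006).

\bibitem{OA} OpenAI, {\it The periodic spin-one Haldane gap}, preprint, github.com/openai/math (2026).

\bibitem{Pe} Y. R. Pei, {\it The massive phase of the two-dimensional Heisenberg model is stable under small anisotropy}, arXiv:2611.01532.

\bibitem{Ph} R. R. Phelps, {\it Lectures on Choquet's Theorem}, 2nd ed., Springer (2001).

\bibitem{Po} A. M. Polyakov, {\it Interaction of Goldstone particles in two dimensions}, Phys. Lett. B {\bf 59}, 79 (1975).

\bibitem{RS} R. Resta, S. Sorella, {\it Electron localization in the insulating state}, Phys. Rev. Lett. {\bf 82}, 370 (1999).

\bibitem{Ti} G.-S. Tian, {\it Charged and spin-excitation gaps in half-filled strongly correlated electron systems: a rigorous result}, arXiv:cond-mat/9807272.

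\bibitem{WZ} C. Wu, S.-C. Zhang, {\it Sufficient condition for absence of the sign problem in the fermionic quantum Monte Carlo algorithm}, Phys. Rev. B {\bf 71}, 155115 (2005).

\bibitem{YOA} M. Yamanaka, M. Oshikawa, I. Affleck, {\it Nonperturbative approach to Luttinger's theorem in one dimension}, Phys. Rev. Lett. {\bf 79}, 1110 (1997).

\bibitem{YZ} C. N. Yang, S.-C. Zhang, {\it $SO_4$ symmetry in a Hubbard model}, Mod. Phys. Lett. B {\bf 4}, 759 (1990).

\end{thebibliography}

\end{document}
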